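\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,stmaryrd,bm,enumerate}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem*{defi*}{Definition}
\newtheorem{assump}[thm]{Assumption}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bI}{\mathbf{I}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bK}{\mathbf{K}}
\newcommand{\bh}{\mathbf{h}}
\newcommand{\bp}{\mathbf{p}}
\newcommand{\be}{\mathbf{e}}
\newcommand{\bff}{\mathbf{f}}
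\newcommand{\DQ}{\mathrm{D}_Q}
\newcommand{\eps}{\varepsilon}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cur}[1]{\llbracket #1\rrbracket}
\newcommand{\step}[1]{\smallskip\noindent\emph{#1}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}

\title{\bf Area minimizing currents within a $C^{2,\alpha}$-submanifold:\\
interior regularity without a center manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof that an area minimizing integral $m$-current in a
$C^{2,\alpha}$-submanifold of Euclidean space has an interior singular set of
Hausdorff dimension at most $m-2$. The proof starts from the theory of
Dir-minimizing maps and the Lipschitz approximation theorems, and it constructs
no center manifold. Instead, we follow the distance from the current to the best
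approximating classical minimal surface. A point where this distance vanishes to
infinite order is regular, and a covering argument bounds the dimension of the
set of all other points.
\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Fix integers $m\ge2$, $n\ge1$, $\bar n\ge0$, a H\"older exponent
$\alpha\in(0,1]$, and an embedded $(m+\bar n)$-dimensional submanifold
$\Sigma\subset\R^{m+n}$ of class $C^{2,\alpha}$. We adopt the definitions of
Nardulli and Resende \cite{NR}. The remaining notation is collected in
Section~\ref{S:pre}.

\begin{defi*}
Let $T$ be an integral $m$-current supported in $\Sigma$. A point of
$\spt T\setminus\spt\partial T$ is \emph{regular} if, near that point, $\spt T$
is an $m$-dimensional $C^{2,\alpha}$-submanifold. The other points of
$\spt T\setminus\spt\partial T$ form the \emph{interior singular set}
$\operatorname{Sing}_{\rm i}(T)$.
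\end{defi*}

\begin{defi*}
The current $T$ is \emph{area minimizing} in $\Sigma\cap U$, with $U$ open, if
$\|T\|(U)\le\|T+\partial S\|(U)$ whenever $S$ is an integral $(m+1)$-current
supported in $\Sigma\cap U$.
\end{defi*}

Our purpose is to give a new proof of the main theorem of \cite{NR}.

\begin{thm}\label{T:main}
If $T$ is an area minimizing integral $m$-current in $\Sigma$, then
\[
\dim_{\cH}\operatorname{Sing}_{\rm i}(T)\le m-2 .
\]
\end{thm}

Holomorphic curves such as $\{z^2=w^3\}\subset\mathbb C^2$ show that the bound
is sharp. As noted in \cite{NR}, the embedding theorem of Jacobowitz \cite{Jac}
transfers it to Riemannian metrics of class $C^{2,\alpha}$.

The theorem is due to Almgren \cite{Alm} for $\Sigma\in C^5$, and to De Lellis
and Spadaro \cite{DS1,DS2,DS3,DS4,DS5} for $\Sigma\in C^{3,\alpha}$. Both proofs
glue local averages of the sheets of $T$ into a center manifold, over which the
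current is then blown up. The argument of \cite{NR} adapts this construction.
More recently, Krummel and Wickramasekera \cite{KW3,KW4} have simplified the
dimension bound, and obtained much finer results, by confining the center
manifold to branch points of planar frequency $2$. All the proofs known to us use
a center manifold at some stage. The one below does not.

\subsection*{General framework}

Let $\bh(p,r)$ be the error of the best uniform approximation of
$\spt T\cap\bB_r(p)$ by one classical minimal surface of $\Sigma$
(Definition~\ref{D:h}). The surface may change freely with $p$ and $r$. We prove
two independent statements about points of integer density.

First, if $\bh(p,r)$ vanishes to infinite order as $r\downarrow0$, then $p$ is
regular (Theorem~\ref{T:UC}). Suppose that $T$ is within $h$ of a minimal graph.
One Dirichlet problem moves this graph to within $h^{1+\sigma}$ of the average
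of the sheets. The frequency function then gives a three-ball inequality, valid
until the distance has dropped to about $h^{1+\sigma}$. Applying it at the radii
where the distance equals $\exp(-b^k)$ yields a numerical recursion that rules
out infinite order.

Second, the points of finite order have dimension at most $m-2$
(Theorem~\ref{T:finite}). In every small ball there is an alternative. Either the
points of the given density lie near a set of dimension $m-2$, or the blow-up
collapses to a single sheet and $\bh$ drops by an arbitrarily large factor. In
both cases a suitable covering halves the weight $r^s\bh^\theta$, where $s>m-2$
and $\theta>0$ are arbitrary. This suffices to bound the dimension.

\subsection*{What is new in this work}

The weighted covering turns a trivial blow-up into useful information. Hence we
never need to bound the frequency at prescribed scales, and the frequency is used
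only where $\bh$ is smaller than every power of $r$. There, crude estimates at a
single scale are enough. As a result the proof needs no Whitney decomposition,
stopping conditions, gluing, splitting-before-tilting estimates or intervals of
flattening, even when $\Sigma$ is Euclidean.

Beyond classical material, our inputs are the linear theory of \cite{DS1} and two
approximation results of \cite{DS3}, all stated in Section~\ref{SS:lit}. They
require at most $\Sigma\in C^2$ and are also taken for granted in \cite{NR}. We
use nothing from \cite{DS4,DS5,NR}.

The low regularity of $\Sigma$ is handled by harmonic coordinates, as in DeTurck
and Kazdan \cite{DK}. In these coordinates the metric is $C^{2,\alpha}$ and
minimal surfaces are $C^{3,\alpha}$. No such gain is possible in the Euclidean
coordinates. For example, if $M$ is only $C^{2,\alpha}$,
$\Sigma=M\times\R^{\bar n}$ and $T=Q\cur{M\times\{0\}}$, then a center manifold
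containing the contact set is $M\times\{0\}$ itself. For this reason we could not
rely on the $C^{3,\kappa}$ regularity stated in \cite{NR} for the external center
manifold.

Several ingredients have precedents. Approximation by minimal graphs, the
differential inequality in Lemma~\ref{L:height}, and the elliptic correction of
the average appear in the work of Brena, De Lellis and Franceschini \cite{BDF} on
stationary varifolds. The preprints \cite{OAI1,OAI2} glue such local fits and use
a frequency function to prove the bound $m-1$ for stationary integral varifolds
in Euclidean space. Proposition~\ref{P:center} is a variant of these fitting
steps. Brena and Decio \cite{BD} proved Theorem~\ref{T:UC} in Euclidean space
when the minimal surface is fixed, using the machinery of \cite{DS4,DS5}. The
frequency function is Almgren's. We treat its variable coefficients in the manner
of \cite{AKS,GL}, with a weight as in \cite{Kuk}. The comparison in
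Lemma~\ref{L:height} is classical, see \cite{HS}, and iterated coverings are
familiar from quantitative stratification \cite{CN}. As far as we know, the
weighted covering and the recursion proving Theorem~\ref{T:UC} are new in this
setting.

\section{Preliminaries and distance to minimal surfaces}\label{S:pre}

We write $\bB_r(p)$ for ambient balls, $B_r(x)$ for balls in
$\pi_0=\R^m\times\{0\}$, $\bp$ for the projection onto $\pi_0$, and
$\bC_r(x)=\bp^{-1}(B_r(x))$. The center is omitted when it is the origin.
``Over $A$'' means ``in $\bp^{-1}(A)$''. The current $T_{p,r}$ is the image of $T$
under $q\mapsto(q-p)/r$. For an integer $Q\ge1$, $\DQ$ is the set of points of
$\spt T\setminus\spt\partial T$ of density $Q$. For a $Q$-valued map
$u=\sum_i\cur{u_i}$, we denote its graph current by $\bG_u$ and set
\[
|u|^2=\sum_i|u_i|^2,\qquad \bar u=\frac1Q\sum_iu_i,\qquad
\mathring u=\sum_i\cur{u_i-\bar u}.
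\]
A constant is \emph{geometric} if it depends only on $m,n,\bar n,Q,\alpha$.
Constants are geometric unless we say otherwise. The case $\bar n=0$ of
Theorem~\ref{T:main} is the constancy theorem, so we assume $\bar n\ge1$. We also
assume $\alpha<1$; for $\alpha=1$ see Remark~\ref{R:one}.

\subsection{Results from the literature}\label{SS:lit}

We use freely the monotonicity formula, the constancy theorem, and the
compactness of area minimizing currents, with convergence of masses and supports
\cite{Sim}. We also use the Schauder and $L^p$ estimates \cite{GT} and the basic
calculus of $Q$-valued maps and their graphs \cite{DS1,DS2}. Almgren's
stratification \cite[Theorem 35.3]{Sim}, \cite{Whi} gives
\begin{equation}\label{E:strat}
\dim_{\cH}\Big(\spt T\setminus\big(\spt\partial T\cup\textstyle\bigcup_Q\DQ\big)\Big)\le m-2 .
\end{equation}

\begin{thm}[Linear theory; {\cite[Theorem 0.9, Proposition 3.22, Lemma 3.23]{DS1}}]\label{T:linear}
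There is a geometric $\kappa\in(0,\frac12)$ with the following property. If $u$ is
a Dir-minimizing $Q$-valued map on $B_{1/2}$, then $w=\mathring u$ is
Dir-minimizing and continuous, and
$[w]_{C^{0,2\kappa}(B_{1/4})}\le C\|Du\|_{L^2}$. Either $|w|\equiv0$, or the set
$\{|w|=0\}$ has Hausdorff dimension at most $m-2$.
\end{thm}

\begin{thm}[Lipschitz approximations; {\cite[Proposition 3.2, Theorem 2.4]{DS3}}]\label{T:DS}
Let $r\le1$ and let $R$ be an integral $m$-current with bounded support in a
Euclidean space. Assume that $\partial R=0$ in $\bC_{4r}$ and
$\bp_\sharp R=Q\cur{B_{4r}}$. Set
\[
\be(A)=\|R\|(\bp^{-1}A)-Q|A|=\frac12\int_{\bp^{-1}A}|\vec R-\vec\pi_0|^2\,d\|R\|,
\qquad E=\frac{\be(B_{4r})}{|B_{4r}|}.
\]
\begin{enumerate}[\upshape(a)]
\item Let $16^mE<\lambda<1$. Let $K$ be the set of $x\in B_{3r}$ such that
$\sup\be(B)/|B|<\lambda$, the supremum being over balls with
$x\in B\subset B_{4r}$. Then $R=\bG_f$ over $K$, for a $Q$-valued map $f$ with
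$\Lip f\le C\sqrt\lambda$.
\item There are geometric $\eps_1>0$ and $\gamma_1\in(0,\frac12]$ as follows. Let
$R$ be area minimizing in an entire $C^2$ graph over a subspace containing
$\pi_0$, and let $\mathbf A$ be the supremum of the second fundamental form of
this graph. Assume that its slope, $\mathbf A$ and $E$ are less than $\eps_1$,
and put $\bar E=E+r^2\mathbf A^2$. Then there are a $Q$-valued map $f$ on $B_r$
and a set $K\subset B_r$ such that $R=\bG_f$ over $K$ and
\[
\Lip f\le C\bar E^{\gamma_1},\qquad
|B_r\setminus K|+\Big|\be(B_r)-\frac12\int_{B_r}|Df|^2\Big|\le C\bar E^{1+\gamma_1}r^m .
\]
\end{enumerate}
\end{thm}

We need (b) only through the estimate
\begin{equation}\label{E:cubic}
\int_{\bC_r}|\vec R-\vec\pi_0|^3\,d\|R\|\le C\bar E^{1+\gamma_1}r^m .
\end{equation}
To prove it, note that $|\vec R-\vec\pi_0|\le C\bar E^{\gamma_1}$ over $K$. The
Taylor expansion of the area gives
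$\be(K)\ge\frac12\int_K|Df|^2-C\int_K|Df|^4$. So the mass of $R$ over
$B_r\setminus K$ is at most $C\bar E^{1+\gamma_1}r^m$, and \eqref{E:cubic}
follows.

As usual, \eqref{E:cubic} applies to small pieces of $T$ after $\Sigma$ is cut off
and extended to an entire graph. Such a piece remains minimizing, because by the
monotonicity formula a least-mass current with the same boundary cannot reach
the modified region.

\subsection{Harmonic coordinates and minimal graphs}

\begin{lemma}[Harmonic coordinates]\label{L:harm}
Each $p\in\Sigma$ has a neighborhood with a $C^{2,\alpha}$ parametrization
$\bff$, with $\bff(0)=p$, such that $g_{ij}=\partial_i\bff\cdot\partial_j\bff$ is
of class $C^{2,\alpha}$ and $g(0)=\Id$.
\end{lemma}

\begin{proof}
The induced metric is $C^{1,\alpha}$ in any $C^{2,\alpha}$ chart. Hence harmonic
coordinates exist and are $C^{2,\alpha}$ \cite{DK}. A linear change gives
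$g(0)=\Id$. Writing derivatives of $\bff$ as subscripts, harmonicity means
$g^{kl}\bff_{kl}\cdot\bff_j=0$. The identity
\[
\partial_{kl}g_{ij}=\bff_{ik}\cdot\bff_{jl}+\bff_{il}\cdot\bff_{jk}
-2\bff_{ij}\cdot\bff_{kl}+\partial_i(\bff_{kl}\cdot\bff_j)+\partial_j(\bff_{kl}\cdot\bff_i)
\]
holds for smooth maps, and so in distributions for $C^2$ maps. Multiply it by
$g^{kl}$ and use
$g^{kl}\partial_i(\bff_{kl}\cdot\bff_j)=-(\partial_ig^{kl})\,\bff_{kl}\cdot\bff_j$.
We find $\partial_k(g^{kl}\partial_lg_{ij})\in C^{0,\alpha}$, and Schauder theory
gives $g\in C^{2,\alpha}$.
\end{proof}

\begin{rem}\label{R:one}
If $\Sigma\in C^{2,1}$, we run the whole proof with $\alpha=\frac12$. In the Gauss
formula $\bff_{ij}=\Gamma^k_{ij}\bff_k+\mathrm{II}_{ij}$ the right side is then
Lipschitz, so $\bff\in C^{2,1}$. The regular points found below are points where
$\spt T$ is the image under $\bff$ of a $C^3$ graph. They are therefore regular
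in the $C^{2,1}$ sense.
\end{rem}

Points of a chart are written $(x,y)\in\R^m\times\R^{\bar n}$. We call $\varphi$ a
\emph{minimal graph} if $\{y=\varphi(x)\}$ is minimal for the metric at hand. For
a $C^{2,\alpha}$ metric this is a system
$a^{jl}(x,\varphi,D\varphi)\partial_{jl}\varphi=b(x,\varphi,D\varphi)$, with a
scalar elliptic matrix $a^{jl}$ and with $a,b\in C^{1,\alpha}$. If $\varphi$ is
bounded in $W^{2,2m}\subset C^{1,1/2}$, interior Schauder estimates give
\begin{equation}\label{E:schauder}
\|\varphi\|_{C^{3,\alpha}}\le C\delta^{-C}\quad
\text{at distance $\delta$ from the boundary of its domain.}
\end{equation}

\begin{lemma}[Dirichlet problem]\label{L:dir}
Let $\frac12\le r\le2$ and let $g$ be a metric on $B_r\times\{|y|<\frac12\}$.
Assume $\|g-\Id\|_{C^1}+\|\partial_yg\|_{C^1}\le\eps$ and
$\|w\|_{W^{2,2m}(B_r)}\le\eps$, with $\eps$ small. Then there is a minimal graph
$v$ with $v=w$ on $\partial B_r$ and $\|v\|_{W^{2,2m}}\le C\eps$. If $\{y=0\}$ is
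minimal, then $\|v\|_{W^{2,2m}}\le C\|w\|_{W^{2,2m}}$.
\end{lemma}

\begin{proof}
Let $F(x,y,P)$ be the area integrand for graphs. Its Euler--Lagrange system reads
\[
\Delta v=\mathcal N(v):=(\Id-F_{PP})D^2v-F_{Py}Dv-F_{Px}+F_y .
\]
On a ball of radius $O(\eps)$ in $W^{2,2m}$, the map $\mathcal N$ has Lipschitz
constant $O(\eps)$ into $L^{2m}$. Moreover $\mathcal N(0)=O(\eps)$, and
$\mathcal N(0)=0$ if $\{y=0\}$ is minimal. Apply the $L^p$ estimate for $\Delta$
and the contraction principle.
\end{proof}

\subsection{Models and the two main steps}

\begin{defi}\label{D:h}
A \emph{model} in $\bB_r(p)\subset\R^{m+n}$ is a minimal submanifold of $\Sigma$
which, for some $m$-plane $\pi$, is the graph of a $C^2$ map
$\varphi:\bp_\pi(\bB_r(p))\to\pi^\perp$ with $|D\varphi|+r|D^2\varphi|\le1$. Its
\emph{error} is
\[
\sup\big\{|\bp_{\pi^\perp}(q)-\varphi(\bp_\pi(q))|:\ q\in\spt T\cap\bB_r(p)\big\}.
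\]
We let $\bh(p,r)$ be the infimum of the errors of all models in $\bB_r(p)$.
\end{defi}

Restricting a model shows that
\begin{equation}\label{E:mono}
\bh(q,s)\le\bh(p,r)\qquad\text{whenever }\bB_s(q)\subset\bB_r(p).
\end{equation}

\begin{thm}[Infinite order]\label{T:UC}
If $p\in\DQ$ and $\bh(p,r)=O(r^N)$ as $r\downarrow0$ for every $N$, then $p$ is
regular.
\end{thm}

\begin{thm}[Finite order]\label{T:finite}
For $N\in\mathbb N$, let $S_N$ be the set of $p\in\DQ$ such that
$\bh(p,r)\ge r^N$ for arbitrarily small $r$. Then $\dim_{\cH}S_N\le m-2$.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{T:main}]
By Theorem~\ref{T:UC}, every singular point of $\DQ$ lies in some $S_N$. Now
combine Theorem~\ref{T:finite} with \eqref{E:strat}.
\end{proof}

Suppose that $p_k\to p$ and $r_k\to0$, and let $\bff$ be given by
Lemma~\ref{L:harm} at $p$. The \emph{rescaled charts}
$z\mapsto r_k^{-1}\big(\bff(\bff^{-1}(p_k)+r_kz)-p_k\big)$ converge in
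$C^2_{\rm loc}$ to a linear isometry onto $T_p\Sigma$, which we use as an
identification. The metrics they induce converge to $\Id$ in
$C^{2,\alpha}_{\rm loc}$.

\begin{lemma}[Conical limits]\label{L:cone}
Let $p_k,p\in\DQ$, $p_k\to p$ and $r_k\to0$. Along a subsequence, $T_{p_k,r_k}$
converges to an area minimizing cone $\bK$, and the following hold.
\begin{enumerate}[\upshape(i)]
\item Either $\bK=Q\cur\pi$ for an $m$-plane $\pi$, or all limits of points of
$(\DQ-p_k)/r_k$ lie in a subspace of dimension at most $m-2$.
\item $\bh(p_k,r_k)\le2r_k$ for large $k$, and $\bh(p_k,r_k)=o(r_k)$ if and only if
$\bK=Q\cur\pi$.
\item Take models in $\bB_{r_k}(p_k)$ with errors $o(r_k)$ and read them in the
rescaled charts. Near each compact subset of $\pi\cap\bB_1$, they are graphs over
$\pi$ that are bounded in $C^{3,\alpha}$ and tend to $0$ in $C^3$.
\end{enumerate}
\end{lemma}

\begin{proof}
For each $t>0$, the mass ratio of $T$ in $\bB_{tr_k}(p_k)$ tends to $Q$. This
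follows from monotonicity, by comparison with the density at $p_k$ and with a
fixed small ball about $p$. So $\bK$ is a cone with density $Q$ at its vertex.
Limits of points of $\DQ$ have density at least $Q$, and such points of $\bK$ form
a subspace along which $\bK$ is invariant. A one-dimensional minimizing cone
without boundary is a multiple of a line. This proves (i).

Lemma~\ref{L:dir} with $w=0$, together with \eqref{E:schauder}, gives models that
converge in the rescaled charts to any prescribed $m$-plane through $0$. This
proves the bound and the ``if'' part of (ii). Conversely, rescaled models with
errors $o(r_k)$ subconverge in $C^1$ to a graph containing $\spt\bK\cap\bB_1$. The
cone then lies in the tangent plane $\pi$ of this graph at $0$, so
$\bK=Q\cur\pi$. The limit graph thus contains $\pi\cap\bB_1$, and (iii) follows
from \eqref{E:schauder}.
\end{proof}

\section{Approximation on a minimal graph}\label{S:approx}

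In this section we work in a rescaled chart, at unit scale.

\begin{assump}\label{A:main}
The numbers $\eps>0$ and $h\in(0,1)$ satisfy $\delta:=|\log h|^{-1}\le\eps^2$, and
$\eps$ is below a geometric threshold. Moreover:
\begin{enumerate}[\upshape(a)]
\item $g$ is a metric on $\bB_4\subset\R^{m+\bar n}$, induced by a $C^2$ embedding
$\bff$ into $\R^{m+n}$, and $\|g-\Id\|_{C^{2,\alpha}}+\|D^2\bff\|_{C^0}\le\eps$;
\item $T$ is an integral current in $B_1\times\{|y|<1\}$, without boundary there
and area minimizing for $g$, with $\bp_\sharp T=Q\cur{B_1}$ and
$\|T\|(\bB_s(q))\le2Q|B_s|$ for all $q$ and $s$;
\item $\varphi$ is a minimal graph on $B_1$ with $\|\varphi\|_{C^3}\le\eps$, and
$|y-\varphi(x)|\le h$ on $\spt T$.
\end{enumerate}
\end{assump}

The letter $\gamma$ denotes a positive geometric exponent that may decrease from
line to line. In particular, a bound $C\delta^{-C}h^\gamma$ may be replaced by
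$h^\gamma$.

Let $\nu_1,\dots,\nu_{\bar n}$ be the $g$-orthonormal normal frame of the graph of
$\varphi$ obtained from the vertical basis by the Gram--Schmidt process. The map
\[
\Phi(x,y)=(x,\varphi(x))+\sum_ay^a\nu_a(x),\qquad |y|<\tfrac12,
\]
is within $C\eps$ of the identity in $C^2$. We call the resulting coordinates
\emph{adapted}. On $\spt T$, passing to them moves $x$ by at most $C\eps h$, and
the new $|y|$ is comparable to the old $|y-\varphi(x)|$. We use adapted coordinates
unless we say otherwise, and $\|T\|$, $\vec T$ refer to their Euclidean structure.

The differential $D\Phi$ is affine in $y$, with $C^1$ coefficients in $x$. Hence
$\hat g=\Phi^*g$ satisfies
\begin{equation}\label{E:ghat}
\|\hat g-\Id\|_{C^1}+\|\partial_y\hat g\|_{C^1}+\|\partial_y^2\hat g\|_{C^{0,\alpha}}\le C\eps .
\end{equation}
Let $F(x,y,P)$ be the area integrand for graphs in the metric $\hat g$, and put
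$J(x)=F(x,0,0)$. The fibers are orthogonal to $\{y=0\}$, and $\{y=0\}$ is minimal.
Therefore
\begin{equation}\label{E:crit}
F_P(x,0,0)=0,\qquad F_y(x,0,0)=0 .
\end{equation}
Write an $m$-vector at $(x,y)$ as $\xi=\xi_0\vec\pi_0+\xi'$, with
$\xi'\perp\vec\pi_0$. The mixed entries of $\hat g$ are $O(\eps|y|)$, and
$F(x,y,0)=J+O(\eps|y|^2)$. It follows that
\begin{equation}\label{E:gram}
|\xi|_{\hat g}^2=J^2\xi_0^2+|\xi'|^2+O(\eps)\big(|\xi'|^2+|y|^2\xi_0^2\big).
\end{equation}

\subsection{Height, tilt and Lipschitz approximation}

\begin{lemma}[Height and tilt]\label{L:height}
If $s\ge h$ and $B_{4s}(x_0)\subset B_1$, then
\begin{align}
\sup_{\spt T\cap\bC_s(x_0)}|y|^2&\le Cs^{-m}\int_{\bC_{2s}(x_0)}|y|^2\,d\|T\|,\label{E:sup}\\
\int_{\bC_s(x_0)}|\vec T-\vec\pi_0|^2\,d\|T\|&\le Cs^{m-2}h^2 .\label{E:tilt}
\end{align}
Estimate \eqref{E:sup} also holds in the original coordinates, with
$|y-\varphi(x)|$ in place of $|y|$.
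\end{lemma}

\begin{proof}
Let $\tau=|\vec T'|$, which is comparable to the tangential gradient
$|\nabla^Ty|$. Let $\Gamma^a$ be the vertical Christoffel symbols of $\hat g$. Their
trace on the tangent plane of $T$ vanishes when $|y|=\tau=0$, by minimality. So by
\eqref{E:ghat} it is $O(\eps)(|y|+\tau)$. Hence
\[
\dv_T\nabla\tfrac12|y|^2=|\nabla^Ty|^2-\sum_ay^a\tr_T\Gamma^a\ge c\tau^2-C|y|^2 .
\]
Since $T$ is stationary, $|y|^2$ is a weak subsolution on $T$. Moser iteration
with the Michael--Simon inequality \cite{MS} bounds its value at $q\in\spt T$ by
$Cs^{-m}\int_{\bB_{s/2}(q)}|y|^2\,d\|T\|$. This gives \eqref{E:sup} in both systems
of coordinates. Testing with the square of a cutoff gives
$\int_{\bC_{3s/2}(x_0)}\tau^2\,d\|T\|\le Cs^{m-2}h^2$.

It remains to control the orientation. Let $\Psi(x,y)=(x,\chi(x)y)$, where
$0\le\chi\le1$, $|D\chi|\le C/s$, $\chi=0$ on $B_s(x_0)$, and $\chi=1$ outside
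$B_{3s/2}(x_0)$. The map $\Psi$ preserves $\xi_0$, and
$|(\Psi_\sharp\vec T)'|\le C(\tau+h/s)$. By \eqref{E:gram},
\[
|\Psi_\sharp\vec T|_{\hat g}\le|\vec T|_{\hat g}+C(\tau^2+h^2/s^2).
\]
Over $B_s(x_0)$ the current $\Psi_\sharp T$ equals $Q\cur{B_s(x_0)}$, and its mass
there is $\int_{\bC_s(x_0)}J\,\vec T_0\,d\|T\|$. Comparing $T$ with $\Psi_\sharp T$,
we obtain
\[
\int_{\bC_s(x_0)}\big(|\vec T|_{\hat g}-J\,\vec T_0\big)\,d\|T\|\le Cs^{m-2}h^2 .
\]
By \eqref{E:gram}, the integrand is at least $c|\vec T-\vec\pi_0|^2-Ch^2$.
\end{proof}

\begin{prop}[Lipschitz approximation]\label{P:lip}
There are a $Q$-valued map $u$ on $B_{1-\delta}$ and a Borel set
$K\subset B_{1-\delta}$ such that $T=\bG_u$ over $K$, $(x,u_i(x))\in\spt T$ for
$x\in K$, and
\begin{gather}
|u|\le Ch,\qquad \Lip u\le h^\gamma,\qquad
\int_{B_r}|Du|^2\le\frac{Ch^2}{(1-r)^2}\quad(r\le1-\delta),\label{E:u}\\
|B_{1-\delta}\setminus K|+\|T\|\big(\bp^{-1}(B_{1-\delta}\setminus K)\big)\le h^{2+\gamma}.\label{E:bad}
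\end{gather}
\end{prop}

\begin{proof}
\step{Step 1: a cubic estimate.}
Let $\ell=h^{1-\gamma_1/4}$. Cover $B_{1-\delta/2}$ by balls $B_\ell(x_j)$ such that
the balls $B_{10\ell}(x_j)$ have bounded overlap, and set
\[
e_j=\ell^{-m}\int_{\bC_{10\ell}(x_j)}|\vec T-\vec\pi_0|^2\,d\|T\| .
\]
By \eqref{E:tilt}, $e_j\le Ch^{\gamma_1/2}$ and
$\sum_j\ell^me_j\le C\delta^{-2}h^2$.

The map $\bff\circ\Phi$ has bounded second derivatives and is almost isometric. Let
$\pi_j$ be the affine tangent plane to the image of $\{y=0\}$ at the image of
$(x_j,0)$. The image of the part of $T$ over $B_{10\ell}(x_j)$ lies within
$C(h+\ell^2)\ll\ell$ of $\pi_j$. So in the cylinder of radius $8\ell$ over $\pi_j$
it has no boundary, and by a homotopy it projects with multiplicity $Q$. Its tilt
from $\pi_j$ is comparable to $|\vec T-\vec\pi_0|$, up to an additive error
$C\ell$. Its excess is thus at most $C(e_j+\ell^2)$, and \eqref{E:cubic} gives
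\[
\int_{\bC_\ell(x_j)}|\vec T-\vec\pi_0|^3\,d\|T\|\le
C\ell^m\big(e_j^{1+\gamma_1}+\ell^{2+2\gamma_1}\big).
\]
Since $\ell^{2+2\gamma_1}\le h^{2+\gamma_1}$, summation shows that the measure
$\nu=\bp_\sharp(|\vec T-\vec\pi_0|^3\|T\|)$, restricted to $B_{1-\delta/2}$, has
mass at most $h^{2+\gamma}$.

\step{Step 2: truncation.}
With this $\gamma$, put $t=h^{\gamma/6}$. Let $K$ be the set of $x\in B_{1-\delta}$
such that $\nu(B)\le t^3|B|$ for every ball $B\ni x$. The maximal inequality gives
$|B_{1-\delta}\setminus K|\le Ch^{2+\gamma/2}$. From $a^2\le t^2+a^3/t$ we see that
the excess measure of $T$ satisfies
\[
\be(A)\le Qt^2|A|+\nu(A)/t\qquad\text{for }A\subset B_{1-\delta/2}.
\]
This proves \eqref{E:bad}.

Apply Theorem~\ref{T:DS}(a), with $\lambda=(Q+2)t^2$, on finitely many balls of
radius $\delta/2$ centered at a $\delta/8$-net of $B_{1-\delta}$. Its hypothesis
holds by \eqref{E:tilt}. After removing a null set from $K$, the slices of $T$ over
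$K$ define a map $u$ with $|u|\le Ch$, which is $Ct$-Lipschitz for pairs of points
at distance at most $\delta/8$. It is $Ct$-Lipschitz for the other pairs as well,
since $h/\delta\le t$. Extend $u$ to $B_{1-\delta}$ by \cite[Theorem 1.7]{DS1}. The
energy bound follows from \eqref{E:tilt} on $K$ and from \eqref{E:bad} off $K$.
\end{proof}

We record two consequences. First, let $X=(Y(x),Z(x,y))$ be a $C^1$ field supported
over a compact subset of $B_{1-\delta}$. Since $T$ is stationary, \eqref{E:bad}
bounds the first variation of $\bG_u$:
\begin{equation}\label{E:var}
\Big|\int\sum_i\Big\{F_x\cdot Y+F_y\cdot Z+F\dv Y+F_P:\big(D[Z(x,u_i)]-Du_i\,DY\big)\Big\}\Big|
\le h^{2+\gamma}\|X\|_{C^1}.
\end{equation}
Here $F$ and its derivatives are evaluated at $(x,u_i,Du_i)$.

Second, let $s\ge h$. Suppose that, in the original coordinates, $\spt T$ lies
within vertical distance $\beta$ of a $1$-Lipschitz graph over $B_{4s}(x_0)$. The
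fibers of $\Phi$ are almost vertical, so
\begin{equation}\label{E:fiber}
|\mathring u|\le C\beta\qquad\text{on }K\cap B_{3s}(x_0).
\end{equation}

\subsection{Centering the minimal graph}

\begin{prop}[Centering]\label{P:center}
For every sufficiently small geometric $\sigma>0$, the following holds in the
original coordinates. There is a minimal graph $\psi$ on $B_{1-3\delta}$ with
$\|\psi-\varphi\|_{C^3}\le h^\sigma$ such that, whenever $s\ge h^\sigma$ and
$B_{4s}(x_0)\subset B_{1-3\delta}$,
\begin{equation}\label{E:center}
\sup_{\spt T\cap\bC_s(x_0)}|y-\psi(x)|^2\le
Cs^{-m}\int_{B_{3s}(x_0)}|\mathring u|^2+h^{2+2\sigma}.
\end{equation}
\end{prop}

\begin{proof}
Let $B=B_{1-2\delta}$ and $\ell=h^{\alpha/(2m+8)}$. Let $w=\bar u*\varrho_\ell$,
where $\varrho_\ell$ is an even mollifier at scale $\ell$. Then
$\|w\|_{C^2(B)}\le Ch\ell^{-2}$. Lemma~\ref{L:dir} gives a minimal graph $v$ for
$\hat g$, with $v=w$ on $\partial B$ and $\|v\|_{W^{2,2m}}\le Ch\ell^{-2}$.

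\step{Step 1: $v$ is close to the average.}
Consider the bilinear form
\[
\mathcal B(f,\zeta)=\int D^2_{(y,P)}F(x,0,0)\big[(f,Df),(\zeta,D\zeta)\big].
\]
By \eqref{E:ghat}, its coefficients are $C^{0,\alpha}$ and within $C\eps$ of those
of $\int Df:D\zeta$. So it is coercive on $W^{1,2}_0(B)$. By \eqref{E:ghat} and
\eqref{E:crit},
\[
D_{(y,P)}F(x,y,P)=D^2_{(y,P)}F(x,0,0)(y,P)+O\big((|y|+|P|)^{1+\alpha}\big).
\]
Let $\zeta\in W^{1,2}_0(B)$ have norm $1$, and extend it by zero. Then
\begin{align*}
|\mathcal B(v,\zeta)|&\le C(h\ell^{-2})^{1+\alpha},\\
|\mathcal B(\bar u,\zeta*\varrho_\ell)|&\le C\ell^{-m}(h/\delta)^{1+\alpha},\\
|\mathcal B(w,\zeta)-\mathcal B(\bar u,\zeta*\varrho_\ell)|&\le C\ell^\alpha h/\delta .
\end{align*}
The first line is the equation for $v$. The second is \eqref{E:var} with
$X=(0,\zeta*\varrho_\ell)$, combined with \eqref{E:u} and H\"older's inequality.
The third uses the H\"older continuity of the coefficients and \eqref{E:u}.

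By the choice of $\ell$, all three right sides are at most $h^{1+\gamma}$.
Coercivity gives $\|w-v\|_{W^{1,2}(B)}\le h^{1+\gamma}$. Since
$\|\bar u-w\|_{L^2(B)}\le C\ell h/\delta$, we conclude that
\begin{equation}\label{E:avg}
\|\bar u-v\|_{L^2(B)}\le h^{1+\gamma}.
\end{equation}

\step{Step 2: back to the original coordinates.}
Over $B_{1-5\delta/2}$, the image under $\Phi$ of the graph of $v$ is a minimal
graph $\psi$. It is bounded in $W^{2,2m}$, and
$|\psi-\varphi|\le Ch\ell^{-2}\le h^{1/2}$. Both $\psi$ and $\varphi$ satisfy
\eqref{E:schauder}, so interpolation gives
$\|\psi-\varphi\|_{C^3(B_{1-3\delta})}\le h^\gamma$.

On $\spt T$, the quantity $|y-\psi(x)|$ in the original coordinates is comparable
to $|y-v(x)|$ in the adapted ones, since both are comparable to the distance from
this surface. Also $\sum_i|u_i-v|^2=|\mathring u|^2+Q|\bar u-v|^2$. Hence
\eqref{E:bad} and \eqref{E:avg} give
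\[
\int_{\bC_{2s}(x_0)}|y-\psi(x)|^2\,d\|T\|\le C\int_{B_{3s}(x_0)}|\mathring u|^2+h^{2+\gamma}.
\]
After dilation by $(1-3\delta)^{-1}$, the graph $\psi$ satisfies
Assumption~\ref{A:main} with $3h^{1/2}$ and $2\eps$ in place of $h$ and $\eps$.
Applying \eqref{E:sup} to it proves \eqref{E:center}, provided
$(m+3)\sigma\le\min\{\gamma,1\}$.
\end{proof}

\subsection{Dir-minimizing limits}

\begin{prop}\label{P:limit}
Consider a sequence satisfying Assumption~\ref{A:main} with $\eps_k\to0$, and let
$u_k$ be the maps of Proposition~\ref{P:lip}. A subsequence of $u_k/h_k$ converges
in $L^2(B_{3/4})$ to a map $u$ that is Dir-minimizing in $B_{1/2}$ and satisfies
$\|Du\|_{L^2}\le C$.
\end{prop}

\begin{proof}
Compactness and the bound follow from \eqref{E:u} and
\cite[Proposition 2.11]{DS1}. We may assume that $h_k^{-2}|Du_k|^2\,dx$ converges
weakly to a measure $\mu$. Choose $r\in(\frac12,\frac34)$ with
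$\mu(\partial B_r)=0$, and let $A_t=\overline B_{r+t}\setminus B_r$ for small $t>0$.
Let $\chi$ be a cutoff equal to $1$ on $B_r$ and to $0$ outside $B_{r+t}$, with
$|D\chi|\le C/t$.

Let $\bm\xi$ be Almgren's bi-Lipschitz embedding of the space of $Q$-points into a
Euclidean space, and $\bm\rho$ the Lipschitz retraction onto its image
\cite[Theorem 2.1]{DS1}. Given a Lipschitz $Q$-valued map $f$, set
\[
f_k=\bm\xi^{-1}\circ\bm\rho\big(\chi\,\bm\xi(h_kf)+(1-\chi)\,\bm\xi(u_k)\big).
\]
Then $|f_k|=O(h_k)$, $\Lip f_k\to0$, and $\int_{B_{3/4}}|Df_k|^2=O(h_k^2)$.

The current $\bG_{f_k}-\bG_{u_k}$ is a compactly supported cycle. Comparing $T_k$
with $T_k+\bG_{f_k}-\bG_{u_k}$ and using \eqref{E:bad}, we see that the area of
$\bG_{u_k}$ exceeds that of $\bG_{f_k}$ by at most $o(h_k^2)$. By \eqref{E:gram},
\[
F=J+\tfrac12|P|^2+O(\eps|P|^2+\eps|y|^2+|P|^4).
\]
Therefore $\int_{B_{r+t}}|Du_k|^2\le\int_{B_{r+t}}|Df_k|^2+o(h_k^2)$. Lower
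semicontinuity gives
\[
\int_{B_r}|Du|^2\le\int_{B_r}|Df|^2+C\mu(A_t)
+C\int_{A_t}\big(|Df|^2+t^{-2}\mathcal G(f,u)^2\big),
\]
where $\mathcal G$ is the distance between $Q$-points.

Let $\tilde u\in W^{1,2}$ equal $u$ outside $B_{1/2}$. By
\cite[Proposition 2.5]{DS1}, we can let $f\to\tilde u$ in $L^2$ with
$|Df|\to|D\tilde u|$ in $L^2$. Letting then $t\downarrow0$, we get
$\int_{B_r}|Du|^2\le\int_{B_r}|D\tilde u|^2$.
\end{proof}

\section{Frequency function and unique continuation}

\subsection{A three-ball inequality}

\begin{prop}\label{P:three}
For every sufficiently small geometric $\sigma>0$, the following holds in the
original coordinates. Let Assumption~\ref{A:main} hold, with $g(0)=\Id$ and
$\spt T\subset\{|y|\le|x|^2\}$. Let $h^\sigma\le\rho\le1$ and
$h^{1+\sigma}\le\beta\le h$, and suppose that $|y-\varphi(x)|\le\beta$ on
$\spt T\cap\bC_\rho$. Then, for every $\theta\in(0,1)$,
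\[
|y-\varphi(x)|\le h^{1-\theta-C\eps}\beta^\theta
\qquad\text{on }\spt T\cap\bC_{(1-3\delta)\rho^\theta}.
\]
\end{prop}

\begin{proof}
We pass to adapted coordinates and use the map $u$ of Proposition~\ref{P:lip}.

\step{Step 1: the first variation.}
Write $F=F^0(x,y)+F^1(x,y):P+G(x,y,P)$, where $G$ vanishes to second order at
$P=0$. Let $A(x)$ be $J(x)$ times the inverse of the metric induced on $\{y=0\}$,
and put $\langle P,P'\rangle_A=\sum_{j,l}A^{jl}P_j\cdot P'_l$. For $|P|\le1$,
\begin{gather*}
|G-\tfrac12\langle P,P\rangle_A|+|P|\,|G_P-PA|\le C(|y|+|P|)|P|^2,\\
|G_x|+|G_y|\le C\eps|P|^2 .
\end{gather*}

The affine part $F^0+F^1:P$ is the integrand of a $C^1$ $m$-form $\omega$. Since
$\bG_u$ has no boundary, Cartan's formula shows that its contribution to
\eqref{E:var} is $\bG_u(\iota_Xd\omega)$. The coefficient of $dy^a\wedge dx$ in
$d\omega$ is $\partial_{y^a}F^0-\dv_xF^1_a$, which is $O(\eps|y|)$ by
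\eqref{E:ghat} and \eqref{E:crit}. The other terms of $d\omega$ contain two factors
$dy$ and have coefficients $O(\eps)$. On the $i$-th sheet we may subtract the
tangent vector $(Y,Du_iY)$ from $X$. So the contribution of the affine part is at
most $C\eps\int\sum_i|Z-Du_iY|\,(|u_i|+|Du_i|)$.

Take $Z=\zeta(x)y$, and define
\[
\mathcal E_A(\zeta,Y)=\int\sum_i\Big\{(\zeta+\tfrac12\dv Y)\langle Du_i,Du_i\rangle_A
+\langle Du_i,\,u_i\otimes D\zeta-Du_i\,DY\rangle_A\Big\}.
\]
From \eqref{E:var} and \eqref{E:u} we obtain
\begin{equation}\label{E:EL}
\begin{split}
|\mathcal E_A(\zeta,Y)|\le{}&C\eps\int\sum_i\Big\{|Y||Du_i|^2
+|\zeta u_i-Du_iY|\,(|u_i|+|Du_i|)\Big\}\\
&+h^{2+\gamma}\big(\|\zeta\|_{W^{1,\infty}}+\|Y\|_{W^{1,\infty}}\big).
\end{split}
\end{equation}
By approximation, this holds for Lipschitz $\zeta$ and $Y$ with compact support in
$B_{1-\delta}$.

We now normalize $A$. Since $T$ projects onto $B_1$, we have
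$|\varphi(x)|\le|x|^2+h$. Hence $|\varphi(0)|+|D\varphi(0)|\le C\sqrt h$ and
$|A(0)-\Id|\le C\sqrt h$. So \eqref{E:EL} remains true for $A-A(0)+\Id$, and we may
assume $A(0)=\Id$. The function $\mu=Ax\cdot x/|x|^2$ is then $C\eps$-Lipschitz.
The difference $\mathcal E_A(\zeta/\mu,Y/\mu)-\mathcal E_{A/\mu}(\zeta,Y)$ is
bounded by a multiple of the first term on the right of \eqref{E:EL}. So we may
also replace $A$ by $A/\mu$. The field $V=Ax$ now satisfies
\[
V\cdot x=|x|^2,\qquad DV=\Id+O(\eps|x|).
\]

\step{Step 2: the frequency.}
For $h^{2\sigma}\le r<1-\delta$, let $\chi=\frac12(r^2-|x|^2)_+$ and
$e=\sum_i\langle Du_i,Du_i\rangle_A$. Set
\begin{align*}
\bH&=r^{-m}\int_{B_r}|u|^2, & \bD&=r^{-m}\int\chi e,\\
\bP&=r^{-m}\int_{B_r}\sum_iu_i\cdot Du_iV, & \bR&=r^{-m}\int_{B_r}\sum_i|Du_iV|^2 .
\end{align*}
Put $\widetilde\bH=\bH+h^{2+2\sigma}$, and define the frequency
$\bI=\bD/\widetilde\bH$. We take $\sigma$ so small that
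$r^{-m}h^{2+\gamma}\le\eps r\,h^{2+2\sigma}$ for all these $r$, which is possible
because $\eps\ge\delta\ge h^\sigma$. Differentiating, and applying the divergence
theorem to $|u|^2V$, we find
\begin{equation}\label{E:der}
r\bH'=2\bP+O(\eps r)\bH,\qquad
r\bD'=(2-m)\bD+r^{-m}\int_{B_r}|x|^2e .
\end{equation}
Taking $(\zeta,Y)=(\chi,0)$ in \eqref{E:EL} gives
\begin{equation}\label{E:outer}
|\bD-\bP|\le C\eps r(\widetilde\bH+\bD).
\end{equation}

Next fix $r$, and take $(\zeta,Y)=(\lambda\chi,\chi V)$ with the constant
$\lambda=\bI(r)$. As $D\chi=-x$ in $B_r$, formula \eqref{E:der} gives
\[
r^{-m}\mathcal E_A(\lambda\chi,\chi V)=\lambda(\bD-\bP)+\bR-\tfrac12r\bD'+O(\eps r)\bD .
\]
Let
\[
\bS=r^{-m}\int_{B_r}\sum_i|Du_iV-\lambda u_i|^2=\bR-2\lambda\bP+\lambda^2\bH .
\]
By Young's inequality and $\lambda\widetilde\bH=\bD$, the right side of
\eqref{E:EL}, divided by $r^m$, is at most
$\frac12\bS+C\eps r(\widetilde\bH+\bD)$. Using also $\lambda\bD\ge\lambda^2\bH$, we
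get
\begin{align*}
\tfrac12\widetilde\bH\,r\bI'=\tfrac12r\bD'-\tfrac12\lambda r\bH'
&\ge\bR-2\lambda\bP+\lambda\bD-\tfrac12\bS-C\eps r(\widetilde\bH+\bD)\\
&\ge-C\eps r(\widetilde\bH+\bD).
\end{align*}
Thus $e^{C\eps r}(1+\bI)$ is nondecreasing.

\step{Step 3: integration.}
Let $W=r\widetilde\bH^{1/2}$. By \eqref{E:der} and \eqref{E:outer},
$rW'/W=(1+O(\eps))(1+\bI)$. Hence $rW'/W$ is positive, and its value at any radius
is at most $1+C\eps$ times its value at any larger radius. Set
\[
r_1=(1-\delta)\rho,\qquad r_2=(1-\delta)\rho^\theta,\qquad r_3=1-\delta,\qquad
\theta'=\frac{\theta}{1+C\eps}.
\]
Integrating in $\log r$, we obtain
$W(r_2)\le W(r_3)^{1-\theta'}W(r_1)^{\theta'}$.

Proposition~\ref{P:lip} and the hypotheses give $\widetilde\bH(r_3)\le Ch^2$ and
$\widetilde\bH(r_1)\le C\beta^2$. Now apply \eqref{E:sup} with
$s=\delta\rho^\theta/4$, and use \eqref{E:bad}. On the part of $\spt T$ over
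$B_{(1-2\delta)\rho^\theta}$,
\[
|y|\le C\delta^{-m/2}\widetilde\bH(r_2)^{1/2}
\le C\delta^{-m/2}\,h^{1-\theta}\beta^\theta\Big(\frac h{\beta\rho}\Big)^{\theta-\theta'} .
\]
The last factor is at most $h^{-C\eps}$. So is $C\delta^{-m/2}$, because
$h^{-\eps}\ge\exp(\delta^{-1/2})$. Returning to the original coordinates completes
the proof.
\end{proof}

\subsection{Points of infinite order}

Fix $\sigma$ for which Propositions~\ref{P:center} and \ref{P:three} both hold.

\begin{proof}[Proof of Theorem~\ref{T:UC}]
We work in the chart of Lemma~\ref{L:harm} at $p$. In this proof, constants may
depend on $T$, $\Sigma$ and $p$.

\step{Step 1: a fixed plane and uniform bounds.}
Call a sequence \emph{negligible} if it is $O(2^{-jN})$ for every $N$. Choose
models $M_j$ in $\bB_{2^{-j}}(p)$ with negligible errors. By Lemma~\ref{L:cone},
for large $j$ there is a plane $\pi_j$ with the following property. After dilation
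by $2^j$, the current is close to $Q\cur{\pi_j}$, and $M_j$, $M_{j+1}$ are graphs
over the disc of radius $\frac13$ in $\pi_j$, small in $C^3$ and bounded in
$C^{3,\alpha}$. Since $T$ projects onto this disc, the difference of the two
functions is negligible in $C^0$. By interpolation, it is negligible in $C^3$.

Consequently, the tangent planes of the $M_j$ at their points nearest to $0$
converge, with negligible error. After a rotation the limit is $\pi_0$, and we may
take $\pi_j=\pi_0$ for large $j$. Then $M_j$ is the graph of a function $\varphi_j$
over $B_{2^{-j-1}}$, and the quantities $\varphi_j(0)$, $D\varphi_j(0)$ and
$\|\varphi_{j+1}-\varphi_j\|_{C^3(B_{2^{-j-2}})}$ are negligible. Summing, the norms
$\|\varphi_j\|_{C^3}$ are bounded.

We thus find $r_0<1<\Lambda$ such that, once $T$ is restricted to
$B_{r_0}\times\{|y|<r_0\}$,
\[
\bp_\sharp T=Q\cur{B_{r_0}},\qquad \spt T\subset\{|y|\le\Lambda|x|^2\},
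\]
and the function
\[
\bh^*(r)=\inf\Big\{\sup_{\spt T\cap\bC_r}|y-\varphi(x)|:\ \varphi
\text{ is a minimal graph on }B_r,\ \|\varphi\|_{C^3}\le\Lambda-r\Big\}
\]
is $O(r^N)$ for every $N$. This function is nondecreasing. By \eqref{E:schauder}
and the Arzel\`a--Ascoli theorem, it is left continuous and the infimum is
attained. If $\bh^*(r)=0$ for some $r>0$, then $\spt T\cap\bC_r$ is a $C^3$ graph
and $p$ is regular. We assume that $\bh^*>0$ and derive a contradiction.

\step{Step 2: the recursion.}
Fix $b>1$ with $b^2<1+\sigma/2$. For large $k$, set
\[
\eta_k=\exp(-b^k),\qquad r_k=\max\{r\le r_0:\bh^*(r)\le\eta_k\},\qquad
\Delta_k=\log\frac{r_k}{r_{k+1}}\ge0 .
\]
Then $r_k\to0$ because $\bh^*>0$. The infinite order of vanishing gives
\begin{equation}\label{E:slow}
\log(1/r_k)=o(b^k).
\end{equation}
We claim that, with $\eps_k=r_k+b^{-k/2}$,
\begin{equation}\label{E:rec}
\Delta_{k+1}\ge b(1-C\eps_k)\Delta_k-Cb^{-k}\qquad\text{for large }k .
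\end{equation}

Let $\varphi$ attain $\bh^*(r_k)$. From $|\varphi|\le\Lambda|x|^2+\eta_k$ we get
$|\varphi(0)|+|D\varphi(0)|\le C\sqrt{\eta_k}\le r_k^2$. The same holds with $k+2$ in
place of $k$. Dilate by $1/r_k$, and put
\[
h=\eta_k/r_k,\qquad\beta=\eta_{k+2}/r_k,\qquad\rho=r_{k+2}/r_k .
\]
Assumption~\ref{A:main} holds with $\eps=C\eps_k$, the mass bound coming from
monotonicity. By \eqref{E:slow},
\[
\delta=(1+o(1))b^{-k},\qquad \rho\ge h^{o(1)},\qquad h^{1+\sigma/2}\le\beta\le h .
\]

Let $\psi$ be given by Proposition~\ref{P:center}. The graphs attaining
$\bh^*(r_k)$ and $\bh^*(r_{k+2})$ are $1$-Lipschitz. So \eqref{E:fiber},
\eqref{E:bad} and \eqref{E:center}, used with $s=\delta/4$ and with
$s=\delta\rho/4$, give
\[
|y-\psi|\le Ch\ \text{ on }\spt T\cap\bC_{1-4\delta},\qquad
|y-\psi|\le C\beta\ \text{ on }\spt T\cap\bC_{(1-4\delta)\rho}.
\]
Apply Proposition~\ref{P:three} to $\psi$, after dilation by $(1-4\delta)^{-1}$. For
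$\theta\in(0,1)$, it gives $|y-\psi|\le h^{1-\theta-C\eps_k}\beta^\theta$ on
$\spt T\cap\bC_{(1-10\delta)\rho^\theta}$.

Undo the dilations. The $C^3$ norm of $\psi$ is then at most
$\Lambda-r_k+r_k^{-2}h^\sigma\le\Lambda-(1-10\delta)r_k$. So $\psi$ is admissible in
the definition of $\bh^*$, and
\[
\bh^*\big((1-10\delta)\,r_k^{1-\theta}r_{k+2}^\theta\big)\le
\eta_k^{1-\theta-C\eps_k}\eta_{k+2}^\theta .
\]
The right side equals $\eta_{k+1}$ for
$\theta=\frac1{b+1}+\frac{C\eps_k}{b^2-1}$. For this $\theta$, the definition of
$r_{k+1}$ gives $r_{k+1}\ge(1-10\delta)r_k^{1-\theta}r_{k+2}^\theta$. That is,
$\Delta_k\le\theta(\Delta_k+\Delta_{k+1})+Cb^{-k}$, which is \eqref{E:rec}.

\step{Step 3: conclusion.}
Since $r_k\to0$, we have $\sum_k\Delta_k=\infty$, so $b^k\Delta_k$ is unbounded. Fix
$b'\in(1,b)$. If $k$ and $b^k\Delta_k$ are both large enough, then \eqref{E:rec}
gives $\Delta_{k+1}\ge b'\Delta_k$, and the same conditions hold at $k+1$. Thus
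$\Delta_k$ eventually grows geometrically. In particular, the sequences $r_k$,
$\eps_k$ and $b^{-k}/\Delta_k$ are summable from some index on. Then \eqref{E:rec}
reads $\Delta_{k+1}\ge b(1-a_k)\Delta_k$ with $a_k\ge0$ summable. Hence
$\Delta_k\ge cb^k$ for large $k$, contradicting \eqref{E:slow}.
\end{proof}

\section{Blow-up argument}

\subsection{The limit of $\bh$}

\begin{prop}[Blow-up]\label{P:blow}
Let $p_k,p\in\DQ$, $p_k\to p$ and $r_k\to0$. Suppose that
$T_{p_k,r_k}\to Q\cur{\pi_0}$ and $\bh(p_k,4r_k)>0$. Along a subsequence, there is
a Dir-minimizing map $w$ on $B_{1/2}$, with $\bar w=0$ and
$[w]_{C^{0,2\kappa}(B_{1/4})}\le C$, such that the following holds. If
$q_k\in\DQ$, $(q_k-p_k)/r_k\to x\in\overline B_{1/8}$ along any further
subsequence, and $0<\rho\le\frac1{64}$, then
\begin{equation}\label{E:blow}
C^{-1}|w(x)|\le\liminf_k\frac{\bh(q_k,\rho r_k)}{\bh(p_k,4r_k)}
\le\limsup_k\frac{\bh(q_k,\rho r_k)}{\bh(p_k,4r_k)}\le C\sup_{B_{6\rho}(x)}|w| .
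\end{equation}
\end{prop}

The map $w$ is allowed to vanish identically.

\begin{proof}
Choose models in $\bB_{4r_k}(p_k)$ with errors at most $2\bh(p_k,4r_k)$. By
Lemma~\ref{L:cone}, Assumption~\ref{A:main} holds in the rescaled charts with
$h_k=C\bh(p_k,4r_k)/r_k$ and some $\eps_k\to0$. Let $u$ be the limit given by
Proposition~\ref{P:limit}, and let $w=\mathring u$. Theorem~\ref{T:linear} gives the
stated properties of $w$. Moreover, $\mathring u_k/h_k\to w$ in $L^2$.

The graphs $\psi_k$ of Proposition~\ref{P:center} tend to $0$ in $C^3$, so they
provide models in $\bB_{\rho r_k}(q_k)$. The upper bound in \eqref{E:blow} is then
\eqref{E:center} with $s=2\rho$.

For the lower bound, choose models in $\bB_{\rho r_k}(q_k)$ with errors at most
$\bh(q_k,\rho r_k)+h_kr_k/k$. By Lemma~\ref{L:cone}, in the rescaled charts they
are $1$-Lipschitz graphs over $B_{\rho/2}(x)$. By \eqref{E:fiber},
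\[
|\mathring u_k|\le C\big(\bh(q_k,\rho r_k)/r_k+h_k/k\big)
\qquad\text{on }K_k\cap B_{\rho/4}(x),
\]
where $K_k$ is the set of Proposition~\ref{P:lip}. Divide by $h_k$, let
$k\to\infty$, and use \eqref{E:bad} and the continuity of $w$.
\end{proof}

The next lemma forces points of $\DQ$ to converge to zeros of $w$.

\begin{lemma}[Decay at points of density $Q$]\label{L:decay}
For each $p\in\DQ$ there are $\bar r>0$ and $C_p$ such that
$\bh(q,\rho r)\le C_p\,\rho^\kappa\,\bh(q,r)$ for all
$q\in\DQ\cap\bB_{\bar r}(p)$, $r\le\bar r$ and $\rho\le1$.
\end{lemma}

\begin{proof}
Otherwise there are $p_k\to p$ in $\DQ$ and $R_k\to0$ such that
\[
\sup_{r\le R_k}r^{-\kappa}\bh(p_k,r)>k\,R_k^{-\kappa}\bh(p_k,R_k).
\]
The supremum is finite for large $k$, by Lemma~\ref{L:cone}(ii). Choose $r_k\le R_k$
at which at least half of it is attained. Then $\bh(p_k,r_k)>0$, and
$R_k/r_k\to\infty$ by \eqref{E:mono}. Moreover,
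\begin{equation}\label{E:growth}
\bh(p_k,tr_k)\le2t^\kappa\,\bh(p_k,r_k)\qquad\text{for }0<t\le R_k/r_k .
\end{equation}
Pass to a subsequence along which $T_{p_k,r_k}$ converges to a cone $\bK$. If
$t_k\to\infty$ slowly enough, then $T_{p_k,t_kr_k}\to\bK$ as well. By
\eqref{E:growth}, $\bh(p_k,t_kr_k)\le4t_k^\kappa r_k=o(t_kr_k)$. So $\bK$ is a plane
of multiplicity $Q$, by Lemma~\ref{L:cone}(ii).

Fix $t\ge64$, and apply Proposition~\ref{P:blow} with the radii $tr_k$ and with
$q_k=p_k$. The lower bound and \eqref{E:growth} give $|w(0)|\le C(\rho t)^\kappa$ for
every small $\rho$. Hence $|w(0)|=0$. The upper bound with $\rho=1/t$, together with
\eqref{E:growth}, then gives
\[
\frac1{2(4t)^\kappa}\le C\sup_{B_{6/t}}|w|\le Ct^{-2\kappa}.
\]
As $C$ is geometric, this is false for large $t$.
\end{proof}

\subsection{Points of finite order}

Fix $s>m-2$ and $\theta>0$, and give the ball $\bB_r(q)$ the weight
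\[
\mathcal W(q,r)=r^s\,\bh(q,32r)^\theta .
\]

\begin{lemma}[Covering]\label{L:cover}
For each $p\in\DQ$ there are $\bar r,\rho_0>0$ as follows. If
$q\in\DQ\cap\bB_{\bar r}(p)$ and $r\le\bar r$, then $\DQ\cap\bB_r(q)$ is covered by
finitely many balls $\bB_{t_i}(q_i)$, with centers in $\DQ\cap\bB_r(q)$, such that
\[
\rho_0r\le t_i\le r/2,\qquad
\sum_i\mathcal W(q_i,t_i)\le\tfrac12\mathcal W(q,r).
\]
\end{lemma}

\begin{proof}
Suppose that the statement fails, with $\rho_0=1/k$, for balls $\bB_{r_k}(p_k)$
where $p_k\to p$ and $r_k\to0$. By \eqref{E:mono}, every ball that is allowed in
the covering satisfies
\begin{equation}\label{E:child}
\bh(q_i,32t_i)\le\bh(p_k,32r_k).
\end{equation}
So $\bh(p_k,32r_k)>0$ for large $k$, since otherwise any covering by balls of radius
$r_k/2$ would do.

Pass to a subsequence along which $T_{p_k,8r_k}$ converges to a cone $\bK$, and the
closures of the sets $(\DQ\cap\bB_{r_k}(p_k)-p_k)/8r_k$ converge in the Hausdorff
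distance to a compact set $Z$. If $\bK$ is a plane, let $w$ be given by
Proposition~\ref{P:blow} for the radii $8r_k$. In this case $|w|=0$ on $Z$. Indeed,
\eqref{E:blow}, Lemma~\ref{L:decay} and \eqref{E:mono} give
$|w(x)|\le CC_p\,\rho^\kappa$ for all $x\in Z$ and all small $\rho$.

\step{Case 1: $\bK$ is not a plane, or $|w|\not\equiv0$.}
Then $\cH^s(Z)=0$, by Lemma~\ref{L:cone}(i) or by Theorem~\ref{T:linear}. Cover $Z$
by finitely many open balls of radii $\rho_i\le\frac1{32}$, with
$\sum_i(16\rho_i)^s\le\frac12$. For large $k$, the corresponding balls of radii
$8\rho_ir_k$ cover $\DQ\cap\bB_{r_k}(p_k)$. Discard those that miss this set.
Recenter the others on it and double their radii. By \eqref{E:child}, the resulting
covering has all the required properties, a contradiction.

\step{Case 2: $\bK$ is a plane and $|w|\equiv0$.}
Cover $\DQ\cap\bB_{r_k}(p_k)$ by a bounded number of balls of radius $r_k/256$ with
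centers $q_{i,k}$ in this set. Along a subsequence, \eqref{E:blow} with
$\rho=\frac1{64}$ gives $\bh(q_{i,k},r_k/8)/\bh(p_k,32r_k)\to0$ for each $i$. So the
total weight of the covering is $o(\mathcal W(p_k,r_k))$, again a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:finite}]
Fix $p\in\DQ$, take $\bar r$ and $\rho_0$ from Lemma~\ref{L:cover}, and let
$r_0\le\bar r/4$ be so small that $\mathcal W(p,r_0)<\infty$. Apply the lemma to
$\bB_{r_0}(p)$, then to each ball of the covering, and so on. All centers remain in
$\bB_{2r_0}(p)$. The balls of generation $j$ have radii at most $2^{-j}r_0$ and
total weight at most $2^{-j}\mathcal W(p,r_0)$.

Let $q\in S_N\cap\bB_{r_0}(p)$. It belongs to a chain of balls $\bB_{r_j}(q_j)$, one
from each generation, with $\rho_0r_j\le r_{j+1}\le r_j/2$. Suppose that
$\bh(q,t)\ge t^N$ for some $t\le r_0$, and choose $j$ with $r_{j+1}<t\le r_j$. By
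\eqref{E:mono}, $\bh(q_j,32r_j)\ge t^N\ge(\rho_0r_j)^N$, and so
\[
r_j^{s+N\theta}\le\rho_0^{-N\theta}\,\mathcal W(q_j,r_j).
\]
By the definition of $S_N$, this happens for infinitely many $j$.

Thus, for every $j_0$, the balls of generation at least $j_0$ that satisfy this
inequality cover $S_N\cap\bB_{r_0}(p)$. The sum of the $(s+N\theta)$-th powers of
their radii is at most $2^{1-j_0}\rho_0^{-N\theta}\mathcal W(p,r_0)$. Letting
$j_0\to\infty$ gives $\cH^{s+N\theta}(S_N\cap\bB_{r_0}(p))=0$. Countably many such
balls cover $\DQ$, so $\dim_{\cH}S_N\le s+N\theta$. Finally, let $\theta\downarrow0$
and $s\downarrow m-2$.
\end{proof}

\end{document}
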